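\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Gaussian spin waves without reflection positivity]{Gaussian spin waves for ordered $O(N)$ ferromagnets without reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the classical XY, Heisenberg and $O(N)$ ferromagnets on $\Z^d$, $d\ge3$, with any finite range interaction that has the symmetries of the lattice and couples nearest neighbors. The temperature is fixed, and is arbitrary as long as the spontaneous magnetization is positive. We prove that in a small external field $h$ the transverse spins fluctuate on a length scale $h^{-1/2+o(1)}$, that these fluctuations are asymptotically Gaussian, and that they converge to $N-1$ independent massive Gaussian free fields as $h\to0$ through a set of logarithmic density one. The proof uses no reflection positivity, no Ginibre inequality and no small parameter.
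\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ordered phase of the classical $O(N)$ ferromagnet in dimension $d\ge3$. Each $x\in\Z^d$ carries a unit vector $\sigma_x\in S^{N-1}$, $N\ge2$, and the formal Hamiltonian is
\[
H=-\sum_{\{x,y\}}J(x-y)\,\sigma_x\cdot\sigma_y-h\sum_x\sigma^1_x,\qquad J\ge0,
\]
with the inverse temperature absorbed into $J$ and $h$. The cases $N=2$ and $N=3$ are the XY and Heisenberg models.

Spin-wave theory, which goes back to \cite{Dy}, argues as follows. Suppose the spontaneous magnetization $m_*$ is positive. On large scales the local magnetization should keep the length $m_*$ and change only its direction. A small transverse deviation $\pi\in\R^{N-1}$ of this direction should cost free energy $\frac12\int(\rho|\nabla\pi|^2+m_*h|\pi|^2)$, for some stiffness $\rho$. The transverse spins should then be Gaussian free fields (GFFs) with mass proportional to $\sqrt h$. This reasoning uses neither low temperature nor the form of $J$, so it is expected to hold for every short range ferromagnet in its whole ordered phase.

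The rigorous literature is more restricted. Reflection positivity gives long range order and the infrared bound \cite{FSS}, and from these power law bounds \cite{BFLLS} and low temperature expansions \cite{GO}, but only for special interactions. For the nearest neighbor model at very low temperature, the asymptotics of correlations were obtained by renormalization in \cite{Ba,BO}. For the Villain model at low temperature they were obtained by homogenization in \cite{DW}. In two dimensions, see the recent works \cite{PW,OA}. For $h>0$ correlations decay exponentially \cite{PL,FR,LT}, but these results do not detect the length $h^{-1/2}$. Newman and Wu \cite{NW} proved a Gaussian limit for the XY model when the temperature vanishes with the lattice spacing. In the same regime they conjectured that an external field leads to a GFF of mass $\sqrt h$.

Here we prove a full space version of that picture at fixed temperature, for all $N$ and general finite range couplings, assuming only $m_*>0$. The result falls short of the full prediction in three ways. The covariance is identified only outside a set of fields of logarithmic density zero. The stiffness is allowed to depend on $h$, and we show only that it is bounded and equal to $h^{o(1)}$. Finally, we say nothing about $h=0$.

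The main input is the Lee--Yang theorem. It has long been known to give central limit theorems \cite{IS}, and the Gaussianity in our result follows in that way. The difficulty is to identify the covariance. For this we prove the first step of the heuristic: twisting the direction of the field does not change the length of the local magnetization (Proposition \ref{rigid}). Convexity shows that the length cannot increase. The hard direction is that it cannot decrease, and we obtain it by making the twist angles imaginary, which reverses the sign of the second order change. For imaginary angles the model is a positive measure on currents. A Rayleigh inequality, of the kind known for stable polynomials \cite{CW,BBL}, then bounds the length by a correlation at a fixed distance, which is controlled by the pressure. It follows that the transverse correlation is asymptotically the resolvent of a L\'evy process. Bogoliubov's inequality forces that process to be a Brownian motion on almost all scales.

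Section \ref{model} contains the definitions and the statements. Section \ref{LY} collects consequences of the Lee--Yang theorem. Section \ref{twist} proves the rigidity of the local magnetization, and Section \ref{res} deduces the resolvent identity. The limit is identified in Section \ref{limit}, and Section \ref{open} describes what remains open.

\section{Main Results}\label{model}

Fix $d\ge3$ and $N\ge2$. Let $J:\Z^d\to[0,\infty)$ have finite support, with $J(0)=0$ and $J(e_1)>0$, and be invariant under permutations and sign changes of the coordinates. Let $\Lambda=(\Z/L\Z)^d$ with $L$ large, and let $\la\cdot\ra_{L,h}$ be the Gibbs measure $Z_L(h)^{-1}e^{-H}\prod_{x\in\Lambda}d\sigma_x$, where $d\sigma_x$ is the uniform probability on $S^{N-1}$. The pressure
\[
P(h)=\lim_{L\to\infty}L^{-d}\log Z_L(h)
\]
is convex, and analytic for $h>0$ by the Lee--Yang theorem. Put $m(h)=P'(h)$. Our only further assumption is
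\begin{equation}\label{order}
m_*:=\lim_{h\downarrow0}m(h)>0 .
\end{equation}
It holds, for example, for the nearest neighbor model at low temperature \cite{FSS}. For $N=2$ it then holds for every $J$ with $J(e_1)$ large, by \cite{Gi}.

For $h>0$ let $\la\cdot\ra_h$ be any weak limit point of $\la\cdot\ra_{L,h}$ as $L\to\infty$, and write $\sigma^\perp=(\sigma^2,\dots,\sigma^N)$. Given a length $\xi(h)$ and $f\in C_c(\R^d;\R^{N-1})$, define the fluctuation field
\begin{equation}\label{field}
\Phi_h(f)=\frac{\sqrt{\rho(h)}}{m_*}\,\xi(h)^{-(d+2)/2}\sum_{x\in\Z^d}f\big(x/\xi(h)\big)\cdot\sigma_x^\perp,
\qquad \rho(h)=m_*h\,\xi(h)^2 .
\end{equation}
A set $\mathcal H\subset(0,1)$ has \emph{logarithmic density one} if $\int_\varepsilon^1 1_{\mathcal H}(h)\,\frac{dh}h\sim\log\frac1\varepsilon$ as $\varepsilon\to0$.

\begin{theorem}\label{main}
Assume \eqref{order}. There are a function $\xi(h)$ satisfying
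\begin{equation}\label{xi}
h^{-1/2+o(1)}\le\xi(h)\le Ch^{-1/2}\qquad\text{as }h\to0,
\end{equation}
and a set $\mathcal H$ of logarithmic density one, such that for all $\mu>0$ and $f\in C_c(\R^d;\R^{N-1})$,
\begin{equation}\label{gff}
\lim_{h\to0,\ h\in\mathcal H}\big\la e^{i\Phi_h(f)}\big\ra_{\mu h}
=\exp\Big[-\frac12\int_{\R^d}f\cdot(\mu-\Delta)^{-1}f\,dx\Big].
\end{equation}
Moreover, as $h\to0$ without restriction,
\begin{equation}\label{clt}
\Big|\big\la e^{i\Phi_h(f)}\big\ra_{\mu h}-\exp\big[-\tfrac12\la\Phi_h(f)^2\ra_{\mu h}\big]\Big|\le h^{(d-2)/4+o(1)} .
\end{equation}
\end{theorem}

Thus at a given scale, multiplying the field by $\mu$ multiplies the mass of the limiting GFF by $\sqrt\mu$. If $\mu$ tends to zero slowly enough along a sequence of $h\in\mathcal H$, a diagonal argument gives the massless GFF on $\R^d$.

The covariance in \eqref{gff} comes from the next theorem, which has no exceptional set. Let
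\[
p_h(x)=\frac h{m(h)}\la\sigma^2_0\sigma^2_x\ra_h,\qquad \hat p_h(k)=\sum_xp_h(x)e^{ik\cdot x}.
\]
By Lemma \ref{kernel} below, $p_h$ is a probability distribution that does not depend on the limit point, and $0\le\hat p_h\le1$.

\begin{theorem}\label{resolvent}
Assume \eqref{order}. For every $\mu>0$,
\[
\lim_{h\to0}\ \sup_{k\in\R^d}\Big|\hat p_{\mu h}(k)-\frac{\mu\,\hat p_h(k)}{1+(\mu-1)\hat p_h(k)}\Big|=0 .
\]
\end{theorem}

Without the error term, this identity would say that changing the field adds a constant to the inverse covariance. That is the behavior of a free field under a change of mass.

\section{Consequences of the Lee--Yang theorem}\label{LY}

We use the Lee--Yang theorem in the following form. For $N=2,3$ see \cite{Du,LS}. The general case is \cite[Theorem 1.1]{LY1}; see also \cite{LY2}.

\begin{theorem}\label{leeyang}
On a finite graph with couplings $J_{xy}\ge0$, let $b_x=(b^1_x,b_x^\perp)\in\mathbb C^N$ satisfy $\re b^1_x>|\im b_x^\perp|$ for every $x$, where $|\cdot|$ is the Euclidean norm. Then
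\[
\int\exp\Big[\sum_{\{x,y\}}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_xb_x\cdot\sigma_x\Big]\prod_xd\sigma_x\ne0 .
\]
\end{theorem}

\subsection{Harnack and Rayleigh inequalities}

Write $\psi_x=\sigma^1_x+i\sigma^2_x=r_xe^{i\vartheta_x}$ and $\tau_x=(\sigma^3_x,\dots,\sigma^N_x)$. Under $d\sigma_x$ the angle $\vartheta_x$ is uniform and independent of $\tau_x$, and $r_x^2=1-|\tau_x|^2$. For $z,w\in\mathbb C^\Lambda$ put
\[
Z(z,w)=\int\exp\Big[\sum_{\{x,y\}}J(x-y)\,\sigma_x\cdot\sigma_y+\sum_x(z_x\psi_x+w_x\bar\psi_x)\Big]\prod_xd\sigma_x .
\]
By Theorem \ref{leeyang}, $Z$ does not vanish on $\Omega=\{\re z_x>0,\ \re w_x>0\text{ for all }x\}$. On $\Omega$ let $\la\cdot\ra_{z,w}$ be the normalized, in general complex, expectation, and put $m^+_x=\la\psi_x\ra_{z,w}$ and $m^-_x=\la\bar\psi_x\ra_{z,w}$.

We have
\begin{equation}\label{split}
\sigma_x\cdot\sigma_y=\tau_x\cdot\tau_y+\tfrac12\psi_x\bar\psi_y+\tfrac12\psi_y\bar\psi_x .
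\end{equation}
Expanding in $\psi,\bar\psi$ and integrating the angles shows that $Z$ has nonnegative Taylor coefficients. It also shows that $\la A\ra_{z,w}>0$ for every monomial $A$ in the variables $\psi_x,\bar\psi_x$, whenever all $z_x,w_x$ are positive.

\begin{lemma}\label{pick}
\leavevmode
\begin{enumerate}
\item For every monomial $A$ and every $x$, the ratios $\la A\psi_x\ra_{z,w}/\la A\ra_{z,w}$ and $\la A\bar\psi_x\ra_{z,w}/\la A\ra_{z,w}$ are well defined and have positive real part on $\Omega$.
\item Let $\zeta\mapsto(z(\zeta),w(\zeta))$ be a holomorphic map from the unit disc into $\Omega$, with $z(0)=w(0)$ real. Then
\[
|\la A\ra_{z(\zeta),w(\zeta)}|\le\Big(\frac{1+|\zeta|}{1-|\zeta|}\Big)^{\deg A},\qquad\text{and}\qquad
\Big|\log\frac{m^\pm_x(\zeta)}{m^\pm_x(0)}\Big|\le3\quad\text{for }|\zeta|\le\tfrac12 .
\]
\item If all $z_x,w_x$ are positive, then $\la\psi_x\bar\psi_y\ra_{z,w}\ge m^+_xm^-_y$ for all $x,y$.
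\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on $\deg A$. Suppose that $F=Z\la A\ra_{z,w}$, which is a derivative of $Z$, has no zero in $\Omega$. Regard $F$ as a function of $z_x$ alone. In the integral over $\vartheta_x$, move the contour to $|e^{i\vartheta_x}|=|z_x|^{-1/2}$. This gives $|F|\le Ce^{C\sqrt{|z_x|}}$, with $C$ depending on the other variables. By Hadamard's theorem,
\[
\frac{\partial_{z_x}F}{F}=\sum_j\frac1{z_x-a_j},
\]
where the zeros $a_j$ satisfy $\re a_j\le0$. So this ratio has nonnegative real part on $\Omega$. It is positive at real points, so its real part is positive everywhere by the minimum principle. In particular $\partial_{z_x}F$ has no zero in $\Omega$. The variable $w_x$ is treated in the same way.

(2) Let $q$ be one of the ratios in (1), composed with the given map. Then $\re q>0$ and $q(0)>0$. By Schwarz's lemma, $|q(\zeta)|/q(0)$ lies between $\frac{1-|\zeta|}{1+|\zeta|}$ and its reciprocal. Write $\la A\ra$ as a product of $\deg A$ such ratios, and note that $\la A\ra\le1$ at $\zeta=0$, where the measure is a probability. This proves the first bound. The second follows from $\log3+\pi/2<3$.

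(3) Rotation invariance gives $m^+_x(e^{i\gamma}z,e^{-i\gamma}w)=e^{-i\gamma}m^+_x(z,w)$. Replace $w_y$ by $w_y+i\varepsilon$ with $\varepsilon>0$. The rotated point lies in $\Omega$ for all $\gamma\in(0,\pi/2)$, so $\re(e^{-i\gamma}m^+_x)>0$. Letting $\gamma\uparrow\pi/2$ gives $\im m^+_x\ge0$. Dividing by $\varepsilon$ and letting $\varepsilon\downarrow0$ gives $\partial m^+_x/\partial w_y\ge0$, which is the claim.
\end{proof}

\subsection{The transverse kernel}

Put $m_L(h)=\la\sigma^1_0\ra_{L,h}$ and $p_{L,h}(x)=h\la\sigma^2_0\sigma^2_x\ra_{L,h}/m_L(h)$. Expanding $e^{-H}$ in the spin components shows that $p_{L,h}\ge0$. An infinitesimal rotation in the $(1,2)$ plane gives the Ward identity $\sum_xp_{L,h}(x)=1$. Since $p_{L,h}$ is a multiple of a covariance, its Fourier transform on the dual torus is nonnegative. Thus
\[
u_{L,h}(k):=1-\hat p_{L,h}(k)\in[0,1].
\]

Given $\varphi:\Lambda\to[-1,1]$, we twist the field at $x$ by the angle $\zeta\varphi_x$:
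\begin{equation}\label{tw}
z_x=\tfrac h2e^{-i\zeta\varphi_x},\qquad w_x=\tfrac h2e^{i\zeta\varphi_x},\qquad|\zeta|<1 .
\end{equation}
These points lie in $\Omega$. We write $\la\cdot\ra^\zeta$ for the corresponding expectation, and $Q(h,\zeta)=L^{-d}\log Z(z,w)$. The source term equals $h\sum_x(\cos(\zeta\varphi_x)\sigma^1_x+\sin(\zeta\varphi_x)\sigma^2_x)$, so
\begin{equation}\label{Q2}
-\partial_\zeta^2Q(h,0)=h\,m_L(h)\avg_{x\in\Lambda}\varphi_x\,(\varphi-p_{L,h}*\varphi)_x .
\end{equation}
Here and below, $\avg$ denotes the arithmetic mean.

\begin{lemma}\label{kernel}
For $h>0$ we have $m_L(h)\to m(h)$. The distributions $p_{L,h}$ converge in $\ell^1(\Z^d)$ to $p_h$, which is continuous in $h$. Moreover $u_h:=1-\hat p_h$ satisfies
\begin{equation}\label{bog}
u_h(k)\le\frac{C|k|^2}{h\,m(h)} .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from convexity. By Lemma \ref{pick}(2), the functions $h\mapsto\la\sigma^2_0\sigma^2_x\ra_{L,h}$ are holomorphic and locally bounded in $\re h>0$, uniformly in $L$. For large real $h$ they converge as $L\to\infty$, by Dobrushin's uniqueness criterion in the Wasserstein metric: a single spin in a field $b$ has variance $O(1/|b|)$, so the influences are $O(1/h)$. By Vitali's theorem they converge for all $h>0$, to an analytic limit.

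Next comes Bogoliubov's inequality. For real $\zeta$, rotate $\sigma_x$ by the angle $\zeta\varphi_x$, which moves the twist from the field to the couplings. Jensen's inequality and the symmetry $\sigma^2\to-\sigma^2$ give
\[
Q(h,\zeta)-Q(h,0)\ge-\frac{\zeta^2}{2L^d}\sum_{\{x,y\}}J(x-y)(\varphi_x-\varphi_y)^2 .
\]
Apply this and \eqref{Q2} to $\varphi_x=\cos(k\cdot x)$ and to $\varphi_x=\sin(k\cdot x)$, and add the results. We get $hm_L(h)u_{L,h}(k)\le C|k|^2$ on the dual torus. Averaging over $|k|\le C/R$ shows that $p_{L,h}(|x|\ge R)\le C/(hm_L(h)R^2)$ for $L\ge R$. So no mass escapes as $L\to\infty$, and the remaining claims follow.
\end{proof}

\subsection{A Gaussian approximation}

\begin{lemma}\label{gauss}
Let $g:\Z^d\to\R^{N-1}$ have finite support and satisfy $\|g\|_\infty\le h/2$. Then $W=\sum_xg_x\cdot\sigma^\perp_x$ satisfies
\[
\big|\log\la e^{iW}\ra_h+\tfrac12\la W^2\ra_h\big|\le4\|g\|_1\|g\|_\infty^2/h^2 .
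\]
\end{lemma}

\begin{proof}
It suffices to work on $\Lambda$. Put $R=h/\|g\|_\infty\ge2$. By Theorem \ref{leeyang}, $\log\la e^{tW}\ra_{L,h}=\sum_{n\ge2}c_nt^n$ is holomorphic in $|t|<R$, and there its real part is at most $R\|g\|_1$. The Borel--Carath\'eodory inequality gives $|c_n|\le2\|g\|_1R^{1-n}$. Take $t=i$ and sum over $n\ge3$.
\end{proof}

\section{Rigidity of the local magnetization}\label{twist}

For the twisted field \eqref{tw}, define
\begin{equation}\label{defg}
\Gamma(\zeta)=\avg_{x\in\Lambda}\ \log\frac{m^+_x\,m^-_x}{m_L(h)^2}.
\end{equation}
For real $\zeta$, the product $m^+_xm^-_x$ is the squared length of the magnetization at $x$. Changing the sign of $\zeta$ exchanges $m^+_x$ and $m^-_x$. By this and Lemma \ref{pick}(2),
\begin{equation}\label{gprop}
\Gamma\text{ is even and holomorphic},\qquad \Gamma(0)=0,\qquad|\Gamma(\zeta)|\le6\ \text{ for }|\zeta|\le\tfrac12 .
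\end{equation}
Let $D_L(h)=\sup_\varphi|\Gamma''(0)|$, with the supremum over all $\varphi:\Lambda\to[-1,1]$. By Cauchy's estimate, $D_L(h)\le48$.

\begin{proposition}\label{rigid}
Under \eqref{order}, $\displaystyle\lim_{h\to0}\limsup_{L\to\infty}D_L(h)=0$.
\end{proposition}

We shall bound $\Gamma$ from above on both coordinate axes.

\subsection{Real twists}

\begin{lemma}\label{real}
$\displaystyle\limsup_{h\to0}\limsup_{L\to\infty}\ \sup_\varphi\ \sup_{\zeta\in[-1/2,1/2]}\Gamma(\zeta)\le0$.
\end{lemma}

\begin{proof}
For real $\zeta$ the expectation $\la\cdot\ra^\zeta$ is a probability, and $m^-_x=\overline{m^+_x}$. Let $n_x$ be the unit vector in the $(1,2)$ plane that points along $m^+_x$, and fix $a>0$. Since $Z(z,w)$ has nonnegative Taylor coefficients, the partition function in the field $(an_x)$ is at most $Z_L(a)$. Jensen's inequality therefore gives
\[
\exp\Big[a\sum_x|m^+_x|\Big]\le\Big\la\exp\Big[a\sum_xn_x\cdot\sigma_x\Big]\Big\ra^\zeta\le e^{2hL^d}\,\frac{Z_L(a)}{Z_L(0)} .
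\]
Hence $\avg_x|m^+_x|\le m(a)+2h/a+o(1)$ as $L\to\infty$. By concavity of the logarithm,
\[
\Gamma(\zeta)\le2\log\frac{\avg_x|m^+_x|}{m_L(h)} .
\]
Let $L\to\infty$, then $h\to0$, then $a\to0$, and use \eqref{order}.
\end{proof}

\subsection{Imaginary twists}

Fix an integer $\ell$, and let $\mathcal B$ be a family of $\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$ in $\Lambda$. For $B\in\mathcal B$ put
\[
Y_B=\Big|\avg_{x\in B}\psi_x\Big|^2 .
\]
We first bound these variables in zero field. This is a version of the classical comparison between long range order and spontaneous magnetization \cite{Gr}.

\begin{lemma}\label{block}
For every $a>0$,
\[
\limsup_{\ell\to\infty}\limsup_{L\to\infty}\frac1{aL^d}\log\Big\la\exp\Big[a\ell^d\sum_{B\in\mathcal B}Y_B\Big]\Big\ra_{L,0}\le m(2a)^2 .
\]
\end{lemma}

\begin{proof}
Delete all couplings that do not lie within a single cube. This changes the logarithm by $O(L^d/\ell)+o(L^d)$, so it suffices to consider one cube with free boundary conditions. Let $s=\avg_{x\in B}\psi_x$, and let $\mathcal N$ be a finite $\varepsilon$-net of the closed unit disc. Then
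\[
e^{a\ell^d|s|^2}\le e^{a\ell^d\varepsilon^2}\sum_{v\in\mathcal N}\exp\big[a\ell^d\big(2\re(\bar vs)-|v|^2\big)\big].
\]
The term indexed by $v$ has expectation
\[
\exp\big[\ell^d\big(P(2a|v|)-P(0)-a|v|^2+o(1)\big)\big]\qquad\text{as }\ell\to\infty .
\]
By convexity, $P(2a|v|)-P(0)-a|v|^2\le2a|v|\,m(2a)-a|v|^2\le a\,m(2a)^2$. Let $\varepsilon\to0$.
\end{proof}

When $\zeta$ is imaginary, $\la\cdot\ra^\zeta$ is a complex measure on spins, and Jensen's inequality is not available. However, $z$ and $w$ are then positive, so the expansion in directed currents has positive weights. This expansion is standard for $N=2$; see for instance \cite{vEL}.

\begin{lemma}\label{current}
Fix $\ell$. For $\zeta\in i[-\frac12,\frac12]$ there are random variables $O_B\ge0$, $B\in\mathcal B$, on a common probability space, such that
\begin{equation}\label{prod}
\Big\la\prod_{B\in\mathcal S}Y_B\Big\ra^\zeta=\E\prod_{B\in\mathcal S}O_B\qquad\text{for all }\mathcal S\subset\mathcal B .
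\end{equation}
The family of all $O_B$, as $B,L,h,\varphi$ and $\zeta$ vary, is uniformly integrable.
\end{lemma}

\begin{proof}
Use \eqref{split} and expand in $\psi,\bar\psi$. A configuration consists of the following data:
\begin{itemize}
\item the variables $\tau_x$;
\item for each ordered pair with $J(x-y)>0$, the number $n_{xy}$ of factors $\psi_x\bar\psi_y$;
\item the numbers $k^+_x$ and $k^-_x$ of factors $z_x\psi_x$ and $w_x\bar\psi_x$.
\end{itemize}
Let $\lambda$ be the law of $\tau$ under $d\sigma$. The weight of a configuration is
\[
\prod_{\{x,y\}}e^{J(x-y)\tau_x\cdot\tau_y}\prod_{(x,y)}\frac{(J(x-y)r_xr_y/2)^{n_{xy}}}{n_{xy}!}\prod_x\frac{(z_xr_x)^{k^+_x}(w_xr_x)^{k^-_x}}{k^+_x!\,k^-_x!}\,\lambda(d\tau_x).
\]
Integration of the angles forces the charge $\sum_y(n_{xy}-n_{yx})+k^+_x-k^-_x$ to vanish at each $x$. Let $\E$ be the normalized expectation over these neutral configurations.

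For distinct $x,y\in B$, fix a self-avoiding nearest neighbor path $x=x_0,\dots,x_s=y$ in $B$. The configurations that contribute to $\la\psi_x\bar\psi_y\ra^\zeta$ have charge $-1$ at $x$ and $+1$ at $y$. They carry an extra factor $r_xr_y$, and we call them \emph{sourced}. Adding $1$ to each $n_{x_{j-1}x_j}$ maps them bijectively onto the neutral configurations in which all these numbers are positive. Comparing weights, we find that $\la\psi_x\bar\psi_y\ra^\zeta=\E\,O_{xy}$, where
\[
O_{xy}=r_xr_y\prod_{j=1}^s\frac{2\,n_{x_{j-1}x_j}}{J(e_1)\,r_{x_{j-1}}r_{x_j}} .
\]
Put $O_{xx}=r_x^2$ and $O_B=\avg_{x,y\in B}O_{xy}$. Paths in different cubes are disjoint, so the bijections can be applied simultaneously. This proves \eqref{prod}.

It remains to prove that the $O_{xy}$ are uniformly integrable. For an edge $(v,v')$ of the path, the same bijection and Lemma \ref{pick}(2) give
\[
\E\big[O_{xy}(n_{vv'}-1)\big]=\tfrac12J(e_1)\la\psi_x\bar\psi_y\psi_v\bar\psi_{v'}\ra^\zeta\le\tfrac{81}2J(e_1).
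\]
Hence $\E[O_{xy};\,n_{vv'}>K]\le C/K$.

Next let $v$ be a vertex of the path, and put $\|J\|=\sum_xJ(x)$. Under the sourced weights, the conditional law of $\tau_v$ given all other variables is proportional to $r_v^\kappa e^{b\cdot\tau_v}\lambda(d\tau_v)$, with $\kappa\ge0$ and $|b|\le\|J\|$. Since $r^\kappa$ is nondecreasing in $r$, this law gives the event $\{r_v\le\delta\}$ probability at most $e^{2\|J\|}\lambda(r\le\delta)$. As $\E\,O_{xy}\le9$, we get
\[
\E[O_{xy};\,r_v\le\delta]\le9e^{2\|J\|}\lambda(r\le\delta),
\]
which tends to zero with $\delta$. (For $N=2$ we have $r\equiv1$, and this step is not needed.)

Outside these finitely many events, $O_{xy}$ is bounded by a constant depending only on $K,\delta,\ell$ and $J$. Uniform integrability follows.
\end{proof}

\begin{lemma}\label{imag}
$\displaystyle\limsup_{h\to0}\limsup_{L\to\infty}\ \sup_\varphi\ \sup_{\zeta\in i[-1/2,1/2]}\Gamma(\zeta)\le0$.
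\end{lemma}

\begin{proof}
All $m^\pm_x$ are now positive. By Lemma \ref{pick}(3) and the inequality of arithmetic and geometric means,
\[
\la Y_B\ra^\zeta\ge\Big(\avg_{x\in B}m^+_x\Big)\Big(\avg_{y\in B}m^-_y\Big)\ge\exp\Big[\avg_{x\in B}\log(m^+_xm^-_x)\Big].
\]
The terms in \eqref{defg} are bounded, and the cubes cover all but a fraction $O(\ell/L)$ of $\Lambda$. Therefore
\begin{equation}\label{gY}
\Gamma(\zeta)\le\log\frac{\avg_{B}\la Y_B\ra^\zeta}{m_L(h)^2}+O(\ell/L).
\end{equation}

Fix $a>0$ and $0<t\le a\ell^d$. We estimate $\Pi=\la\prod_B(1+tY_B)\ra^\zeta$ in two ways. For $O\ge0$ we have $O-t^{-1}\log(1+tO)\le\min(O,tO^2/2)$. By Lemma \ref{current} and Jensen's inequality for $\E$,
\[
\log\Pi\ge\sum_B\E\log(1+tO_B)\ge t\sum_B\big(\la Y_B\ra^\zeta-\omega_\ell(t)\big),
\]
where $\omega_\ell(t)\to0$ as $t\to0$, uniformly in $L,h,\varphi$ and $\zeta$.

For the upper bound we return to the spins. We have $|z_x\psi_x+w_x\bar\psi_x|\le2h$, and $Z(z,w)\ge Z_L(0)$ by positivity of the Taylor coefficients. Hence, using also H\"older's inequality,
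\[
\log\Pi\le2hL^d+\log\Big\la e^{t\sum_BY_B}\Big\ra_{L,0}\le2hL^d+\frac t{a\ell^d}\log\Big\la e^{a\ell^d\sum_BY_B}\Big\ra_{L,0}.
\]
Comparing the two bounds gives, as $L\to\infty$,
\[
\avg_B\la Y_B\ra^\zeta\le\omega_\ell(t)+\frac{2h\ell^d}t+\frac1{aL^d}\log\Big\la e^{a\ell^d\sum_BY_B}\Big\ra_{L,0}+o(1).
\]
Insert this in \eqref{gY}, and take the limits $L\to\infty$, $h\to0$, $t\to0$, $\ell\to\infty$ and $a\to0$, in this order. By Lemma \ref{block}, the resulting bound is $\log(m_*^2/m_*^2)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
By \eqref{gprop}, $|\Gamma(\zeta)-\frac12\Gamma''(0)\zeta^2|\le C|\zeta|^4$ for $|\zeta|\le\frac14$, with an absolute constant $C$. The function $\Gamma$ is real on both axes. So for $0<\eta\le\frac14$,
\[
\tfrac12|\Gamma''(0)|\,\eta^2\le\max\{\Gamma(\eta),\Gamma(i\eta)\}+C\eta^4 .
\]
Lemmas \ref{real} and \ref{imag} give $\limsup_{h\to0}\limsup_{L\to\infty}D_L(h)\le2C\eta^2$, and $\eta$ is arbitrary.
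\end{proof}

\section{The resolvent identity}\label{res}

For $\lambda>0$ and $u\in[0,1]$, let
\[
T_\lambda(u)=\frac{\lambda u}{1+(\lambda-1)u}.
\]
The map $T_\lambda$ is increasing and Lipschitz, and it multiplies $u/(1-u)$ by $\lambda$. So $T_\lambda\circ T_{\lambda'}=T_{\lambda\lambda'}$, and $t\mapsto T_{e^t}(u)$ solves $y'=y(1-y)$. Theorem \ref{resolvent}, with $\mu=1/\lambda$, is the statement that
\begin{equation}\label{flow}
\lim_{h\to0}\sup_k\big|u_{h/\lambda}(k)-T_\lambda(u_h(k))\big|=0\qquad\text{for every }\lambda>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{resolvent}]
For the twisted field \eqref{tw}, write $m^\pm_x=a_xe^{\pm i\theta_x}$. Here $a_x$ is even in $\zeta$ and $\theta_x$ is odd. At $\zeta=0$ we have $a_x=m_L(h)$ and
\[
\partial_\zeta m^+_x=ih\sum_y\la\sigma^2_x\sigma^2_y\ra_{L,h}\,\varphi_y .
\]
Hence $\theta_x=\zeta(p_{L,h}*\varphi)_x+O(\zeta^3)$. Also $\avg_xa_x=m_L(h)\big(1+\frac12\Gamma(\zeta)\big)+O(\zeta^4)$. Now
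\[
\partial_hQ=\frac1h\avg_x\,(z_xm^+_x+w_xm^-_x)=\avg_x\,a_x\cos(\zeta\varphi_x-\theta_x),
\]
and therefore
\[
-\partial_h\partial^2_\zeta Q(h,0)=m_L(h)\Big[\avg_x\,(\varphi-p_{L,h}*\varphi)_x^2-\tfrac12\Gamma''(0)\Big].
\]
Let $k$ belong to the dual torus. Add this identity for $\varphi_x=\cos(k\cdot x)$ and for $\varphi_x=\sin(k\cdot x)$, and use \eqref{Q2}. With $u=u_{L,h}(k)$, the result is
\[
\partial_h\big(h\,m_L\,u\big)=m_L\,(u^2+\varepsilon_L),\qquad|\varepsilon_L|\le D_L(h).
\]
Equivalently,
\[
-h\,\partial_hu=u(1-u)+\frac{h\,m_L'}{m_L}\,u-\varepsilon_L .
\]
We have $m_L'\ge0$ and $u\in[0,1]$, and $u(1-u)$ is $1$-Lipschitz on $[0,1]$. For $\lambda\ge1$, Gr\"onwall's inequality thus gives
\[
\big|u_{L,h/\lambda}(k)-T_\lambda(u_{L,h}(k))\big|\le\lambda\Big[\log\frac{m_L(h)}{m_L(h/\lambda)}+\int_{h/\lambda}^hD_L(s)\frac{ds}s\Big].
\]
Let $L\to\infty$, using Lemma \ref{kernel} on the left and Fatou's lemma on the right (recall that $D_L\le48$). The resulting bound does not depend on $k$. It tends to zero as $h\to0$, by \eqref{order} and Proposition \ref{rigid}. This proves \eqref{flow} for $\lambda\ge1$. The case $\lambda<1$ follows by applying the inverse map.
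\end{proof}

\section{Identification of the limit}\label{limit}

Theorem \ref{resolvent} says that $p_h$ is, approximately, geometrically infinitely divisible in the sense of \cite{KMM}. So it resembles the law of a L\'evy process at an exponential time. A L\'evy process spreads at least diffusively, while \eqref{bog} forbids faster spreading. We now make this comparison precise.

\subsection{The length scale}

Let $G$ be a standard Gaussian vector in $\R^d$, and put
\[
S(h,r)=\E\,u_h(G/r)=\sum_xp_h(x)\big(1-e^{-|x|^2/2r^2}\big).
\]
This function is continuous, and $|r\,\partial_rS|\le1$. Since $p_h\le h/m_*$ pointwise, for small $h$ the function $S(h,\cdot)$ is strictly decreasing, and there is a unique $r(h)$ with
\[
S(h,r(h))=\tfrac16 .
\]
The function $r(h)$ is continuous and tends to infinity as $h\to0$. By \eqref{bog}, $r(h)\le Ch^{-1/2}$.

Let $X_h$ be a random vector such that $r(h)X_h$ has law $p_h$, and put
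\[
w_h(k)=u_h(k/r(h))=1-\E\cos(k\cdot X_h).
\]
For $|k|\le1$ we have $1-\cos(k\cdot y)\le3(1-e^{-|y|^2/2})$. Hence $w_h\le\frac12$ on the unit ball.

\begin{lemma}\label{double}
For each integer $j\ge0$, as $h\to0$ and uniformly in $k\in\R^d$,
\begin{equation}\label{star}
T_{4^j}\big(w_h(k/2^j)\big)\ge w_h(k)-o(1).
\end{equation}
Consequently,
\begin{equation}\label{star2}
\limsup_{h\to0}\sup_{|k|\le2^j}w_h(k)\le T_{4^j}(\tfrac12)<1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda>1$ and put $U=u_{\lambda h}(k)$. Since $1-\cos(2^jt)\le4^j(1-\cos t)$, we have $u_{\lambda h}(k/2^j)\ge4^{-j}U$. By \eqref{flow},
\[
T_{4^j}\big(u_h(k/2^j)\big)\ge T_{4^j\lambda}(4^{-j}U)-o(1),\qquad u_h(k)=T_\lambda(U)+o(1).
\]
Moreover,
\[
T_{4^j\lambda}(4^{-j}U)=\frac{\lambda U}{1+(\lambda-4^{-j})U}\ge T_\lambda(U)-\frac1\lambda .
\]
As $\lambda$ is arbitrary, \eqref{star} follows. It implies \eqref{star2}, because $w_h\le\frac12$ on the unit ball.
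\end{proof}

\begin{lemma}\label{grow}
$\displaystyle\liminf_{h\to0}r(h/4)/r(h)\ge2$.
\end{lemma}

\begin{proof}
Suppose that $r(h/4)\le2\gamma\,r(h)$ along a sequence $h\to0$, for some $0<\gamma<1$. By \eqref{flow} and \eqref{star},
\begin{equation}\label{chain}
\tfrac16\ge S\big(h/4,2\gamma r(h)\big)=\E\,T_4\big(w_h(G/2\gamma)\big)+o(1)\ge S\big(h,\gamma r(h)\big)-o(1).
\end{equation}
Subtracting $S(h,r(h))=\frac16$ gives $\E[e^{-|X_h|^2/2}-e^{-|X_h|^2/2\gamma^2}]\to0$. So the probability that $|X_h|$ lies in a given compact subset of $(0,\infty)$ tends to zero. It follows that
\[
\E\,w_h(G/2\gamma)=S(h,2\gamma r(h))\to\tfrac16 .
\]
Now $T_4(w)\ge w+\frac34w(1-w)$, and by \eqref{star2} the function $1-w_h$ is bounded below on every compact set for small $h$. Hence $\liminf\E\,T_4(w_h(G/2\gamma))>\frac16$, which contradicts \eqref{chain}.
\end{proof}

\begin{lemma}\label{density}
We have $r(h)=h^{-1/2+o(1)}$. There is a set $\mathcal H$ of logarithmic density one such that, for every $j\ge1$, $r(h/4^j)/r(h)\to2^j$ as $h\to0$ in $\mathcal H$.
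\end{lemma}

\begin{proof}
The function $F(s)=\log r(e^{-s})-s/2$ is continuous and bounded above on some half-line $[s_0,\infty)$. Put $\delta(s)=F(s+\log4)-F(s)$. Lemma \ref{grow} says that $\liminf_{s\to\infty}\delta(s)\ge0$. This gives $F(s)\ge-o(s)$, which is the first claim. By telescoping, $\int_{s_0}^{t}\delta\le C$ for all $t$. Therefore
\[
\int_{s_0}^t|\delta|=\int_{s_0}^t\delta+2\int_{s_0}^t\delta_-=o(t).
\]
So the bounded nonnegative function $\sum_{j\ge0}2^{-j}\min\{1,|\delta(s+j\log4)|\}$ has Ces\`aro mean zero. By the Koopman--von Neumann lemma, it tends to zero along a set of density one. Let $\mathcal H$ be the image of this set under $s\mapsto e^{-s}$.
\end{proof}

\subsection{The covariance}

Let $\alpha>0$ be the constant determined by $\E\big[\alpha|G|^2/(1+\alpha|G|^2)\big]=\frac16$, and define
\[
\xi(h)=\sqrt\alpha\,r(h).
\]
Then \eqref{xi} holds.

\begin{proposition}\label{cov}
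For all $\mu>0$ and $k\in\R^d$,
\[
\hat p_{\mu h}\big(k/\xi(h)\big)\longrightarrow\frac\mu{\mu+|k|^2}\qquad\text{as }h\to0\text{ in }\mathcal H .
\]
\end{proposition}

\begin{proof}
All limits in $h$ are taken in $\mathcal H$. By Lemma \ref{density} and $|r\,\partial_rS|\le1$, we have $S(h/4^j,2^jr(h))\to\frac16$. By \eqref{flow}, this means that
\[
\E\,T_{4^j}\big(w_h(G/2^j)\big)-\E\,w_h(G)\to0 .
\]
Together with the pointwise inequality \eqref{star}, it gives
\begin{equation}\label{L1}
\E\,\big|T_{4^j}\big(w_h(G/2^j)\big)-w_h(G)\big|\to0\qquad\text{for every }j .
\end{equation}

We first show that $X_h$ is tight. Apply $T_{4^{-j}}$ in \eqref{L1} and use \eqref{star2}. For all $i$ and $j$,
\[
\limsup_{h\to0}\E\big[1-e^{-4^{-j}|X_h|^2/2}\big]=\limsup_{h\to0}\E\,w_h(G/2^j)\le\mathbb P(|G|>2^i)+T_{4^{i-j}}(\tfrac12).
\]
The right side tends to zero when $j\to\infty$ and then $i\to\infty$. This proves tightness.

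Take a subsequence along which $X_h$ converges in law. Then $w_h$ converges locally uniformly to a continuous function $w$, and $w<1$ by \eqref{star2}. Put $v=w/(1-w)$. By \eqref{L1} with $j=1$ and continuity,
\begin{equation}\label{homog}
v(k)=4\,v(k/2)\qquad\text{for all }k .
\end{equation}
By \eqref{flow}, for every $\lambda>0$,
\[
\lambda\,u_{\lambda h}\big(k/r(h)\big)\longrightarrow\lambda\,T_{1/\lambda}(w(k))=\frac{\lambda\,v(k)}{\lambda+v(k)} .
\]
The left side is a conditionally negative definite function of $k$, since $p_{\lambda h}$ is a symmetric probability distribution. Letting $\lambda\to\infty$ shows that $v$ is conditionally negative definite too. It is also real and continuous, with $v(0)=0$. So it has a L\'evy--Khintchine representation
\[
v(k)=k\cdot Ak+\int(1-\cos k\cdot y)\,\nu(dy),
\]
and $4^{-j}v(2^jk)\to k\cdot Ak$ as $j\to\infty$. By \eqref{homog}, $v(k)=k\cdot Ak$.

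The lattice symmetries force $A$ to be a multiple of the identity, and $\E\,w(G)=\frac16$ then gives $v(k)=\alpha|k|^2$. The limit does not depend on the subsequence. This proves the case $\mu=1$, and Theorem \ref{resolvent} gives the general case.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Write $\xi=\xi(h)$. By \eqref{field}, $\Phi_h(f)=\sum_xg_x\cdot\sigma^\perp_x$ with
\[
g_x=\Big(\frac h{m_*\xi^d}\Big)^{1/2}f(x/\xi).
\]
Thus $\|g\|_1\le C(h\xi^d)^{1/2}$ and $\|g\|_\infty\le Ch\,(h\xi^d)^{-1/2}$. By \eqref{xi}, $h\xi^d=h^{1-d/2+o(1)}$, which tends to infinity because $d\ge3$. Lemma \ref{gauss}, applied in the field $\mu h$, has error $O((h\xi^d)^{-1/2})$. This proves \eqref{clt}.

By the $O(N-1)$ symmetry of the transverse components,
\[
\la\Phi_h(f)^2\ra_{\mu h}=\frac{m(\mu h)}{\mu\,m_*}\sum_yp_{\mu h}(y)\ \xi^{-d}\sum_xf\Big(\frac x\xi\Big)\cdot f\Big(\frac{x+y}\xi\Big).
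\]
The inner Riemann sum differs by $o(1)$, uniformly in $y$, from $\int f(s)\cdot f(s+y/\xi)\,ds$. This integral is a bounded continuous function of $y/\xi$. By Proposition \ref{cov}, as $h\to0$ in $\mathcal H$, the law of $y/\xi$ under $p_{\mu h}$ converges weakly to the probability whose density is the kernel of $\mu(\mu-\Delta)^{-1}$. Hence
\[
\la\Phi_h(f)^2\ra_{\mu h}\longrightarrow\int f\cdot(\mu-\Delta)^{-1}f\,dx .
\]
Together with \eqref{clt}, this proves \eqref{gff}. \qed

\section{Open Questions and Future Work}\label{open}

\subsection{Removing the exceptional set}

Proposition \ref{rigid} comes with no rate, since it compares $m(a)$ with $m_*$ at a fixed small field $a$. The errors made at successive scales are therefore not known to be summable. The stiffness $\rho(h)$ could in principle drift slowly downwards and recover on a sparse set of scales, and this is the only source of the exceptional set in Theorem \ref{main}. We expect that it does not happen.

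\begin{conjecture}
Under \eqref{order}, $\rho(h)$ converges to a positive limit as $h\to0$, and \eqref{gff} holds without the restriction $h\in\mathcal H$.
\end{conjecture}

\subsection{Zero field and random couplings}

Every estimate above degenerates when the field is switched off. It remains open, for general $J$, whether the state $\lim_{h\downarrow0}\la\cdot\ra_h$ has the massless GFF as its scaling limit. A second question concerns random ferromagnetic couplings. The proofs of Lemmas \ref{pick} and \ref{gauss} apply on any finite graph, so the Gaussian approximation is unaffected by disorder. To identify the covariance, one would also have to control the spatial oscillations of the phases $\theta_x$ in Section \ref{res}, which translation invariance does for us here.

\end{document}
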